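# Rigid actions on homogeneous spaces for all non-amenable groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ioana and Shalom proved that if $G$ is a semisimple Lie group with finite center and no compact factors, then every lattice of $G$ acts rigidly, in the sense of Popa, on the quotient of $G$ by any lattice. We show that every non-amenable countable group $\Gamma$ is a lattice in a locally compact group $G$ with this property, and that $\Gamma\curvearrowright G/\Gamma$ can be made free and mixing. This solves Popa's problem of determining the groups with a free ergodic rigid action. We also show that every action of a non-amenable group is a quotient of a rigid one, and that every infinite exact group has a free mixing action whose ergodic subequivalence relations are all hyperfinite or rigid.

## Introduction and statement of main results

Popa's relative property (T) for inclusions of finite von Neumann algebras [Po06, Definition 4.2.1] gives rise to two notions in ergodic theory.

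- A probability measure preserving (pmp) action $\Gamma\curvearrowright(X,\mu)$ is called *rigid* when $L^\infty(X)\subset L^\infty(X)\rtimes\Gamma$ has relative property (T).
- A countable pmp equivalence relation $R$ is called *rigid* when $L^\infty(X)\subset L(R)$ does.

An amenable group has no rigid action on a non-atomic space. Popa asked which groups have a free ergodic rigid action [Po06, Problem 5.10.2].

The first examples were algebraic. If $\Gamma$ acts on a countable abelian group $A$, then $\Gamma\curvearrowright\hat A$ is rigid exactly when $(\Gamma\ltimes A,A)$ has relative property (T) [Po06, Proposition 5.1]. Fernós [Fe06] determined the finitely generated groups for which this happens with $A$ of finite non-zero rank. Gaboriau [Ga08] solved Popa's problem for free products, and Ioana [Io07] obtained a weak form of rigidity for all non-amenable groups.

Ioana and Shalom [IS13] turned to homogeneous spaces. Their main theorem says that $\Gamma\curvearrowright G/\Lambda$ is rigid for all lattices $\Gamma,\Lambda$ in a real algebraic group $G$ subject to mild conditions. Bouljihad [Bo15, Bo16] then characterized rigidity for affine actions on homogeneous spaces of real and $p$-adic Lie groups. He obtained free ergodic rigid actions of all finitely generated non-amenable linear groups in characteristic zero with trivial solvable radical, and of products such as $F_2\times\mathbb Z$. To our knowledge, the general problem has remained open.

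We show that, once $G$ is allowed to be locally compact, the conclusion of the Ioana–Shalom theorem is available for every non-amenable group.

**Theorem A.** *Let $\Gamma$ be a non-amenable countable group. There is an action of $\Gamma$ by automorphisms of the compact group $C=(\mathbb Z/2\mathbb Z)^{\mathbb N}$ such that $G=C\rtimes\Gamma$, which contains $\Gamma$ as a cocompact lattice, has the following properties.*

1. *For all lattices $H,\Lambda<G$, the action $H\curvearrowright(G/\Lambda,m_{G/\Lambda})$ is rigid. More generally, $H\curvearrowright(G/\Lambda,\eta)$ is rigid whenever $H<G$ is countable and non-amenable, $\Lambda<G$ is discrete, and $\eta$ is an $H$-invariant probability measure.*
2. *The action $\Gamma\curvearrowright(G/\Gamma,m_{G/\Gamma})$ is free and mixing.*

*If $\Gamma$ has property (T), then $L^\infty(G/\Gamma)\rtimes\Gamma$ is a $\mathrm{II}_1$ factor with property (T).*

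The construction can be carried out over any given action. This yields a strong form of the answer to Popa's problem.

**Corollary B.** *For a countably infinite group $\Gamma$, the following are equivalent.*

1. *$\Gamma$ is non-amenable.*
2. *$\Gamma$ has a free ergodic rigid pmp action.*
3. *Every ergodic pmp action of $\Gamma$ is a quotient of a free ergodic rigid one.*
4. *$\Gamma$ acts on a countably infinite abelian group $A$ so that $(\Gamma\ltimes A,A)$ has relative property (T).*

Ioana and Vaes [IV10] found examples of rigid actions with non-rigid quotients. By (3), every ergodic action of a non-amenable group occurs as a quotient, including the Bernoulli shifts.

Ioana [Io10] proved that each ergodic subequivalence relation of $\mathrm{SL}_2(\mathbb Z)\curvearrowright\mathbb T^2$ is hyperfinite or rigid. In [IS13, Theorem C] this dichotomy was extended to homogeneous actions of discrete subgroups of $\mathrm{SL}_2(\mathbb K)$ and $\mathrm{SL}_2(\mathbb K)\ltimes\mathbb K^2$, for $\mathbb K=\mathbb R,\mathbb C$. We obtain it for a suitable action of any exact group. This class includes all linear groups and all hyperbolic groups.

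**Theorem C.** *Every countably infinite exact group $\Gamma$ has a free mixing pmp action $\Gamma\curvearrowright(X,\mu)$ with the following property. For each subequivalence relation $R$ of its orbit equivalence relation, $X$ splits into $R$-invariant measurable sets $X_0,X_1$ with $R_{|X_0}$ hyperfinite and $R_{|X_1}$ rigid. In particular, if $R$ is ergodic, it is hyperfinite or rigid.*

Our spaces consist of configurations on $\Gamma$ with infinitely many levels. Level $n$ stores level $n+1$, together with a growing part of the whole configuration, in shares placed at neighboring points of $\Gamma$. Any third of the shares recovers the data, and this forces rigidity. Non-amenability leaves enough room for the storage conditions to be satisfied simultaneously, by an invariant measure.

The next section contains criteria for rigidity. The last one states two more general results, Theorems D and E, and gives the proofs.

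## Criteria for rigidity

All probability spaces are standard, and $\Delta$ denotes the diagonal of $X\times X$. Let $\Theta$ be a set of automorphisms of $(X,\mu)$. Call a sequence $\nu_r$ of Borel probability measures on $X\times X$ *$\Theta$-admissible* if:

- both marginals of each $\nu_r$ equal $\mu$;
- $\int f_1(x)f_2(y)\,d\nu_r\to\int f_1f_2\,d\mu$ for all bounded Borel $f_1,f_2$;
- $\|(\theta\times\theta)_*\nu_r-\nu_r\|\to0$ in total variation, for all $\theta\in\Theta$.

We use Ioana's criterion [Io10] in the form given in [IS13, Propositions 1 and 2]. Here $[R]$ is the full group of $R$.

**Proposition 1.** *A pmp action $\Gamma\curvearrowright(X,\mu)$ is rigid if and only if $\nu_r(\Delta)\to1$ for every $\Gamma$-admissible sequence. A countable pmp equivalence relation $R$ is rigid if $\nu_r(\Delta)\to1$ for every $[R]$-admissible sequence.*

By Fatou's lemma, an admissible sequence satisfies
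$$\liminf_r\ \nu_r\Big(\bigcup_iA_i\times A_i\Big)\ \ge\ \sum_i\mu(A_i)\tag{a}$$
for every countable family of disjoint Borel sets $A_i$.

We verify the criterion by a descent argument. Call a list $\theta_1,\dots,\theta_m$ of elements of a group *symmetric* if $m$ is even and $\theta_{s+m/2}=\theta_s^{-1}$ for $s\le m/2$. Repetitions are allowed.

**Proposition 2.** *Let $\theta_1,\dots,\theta_m$ be a symmetric list of automorphisms of a Borel space $Z$, and let $h:Z\to\mathbb N$ be Borel. Let $W$ be the set of $z$ such that $h(\theta_sz)<h(z)$ for at least $2m/3$ indices $s$. Then every finite positive measure $\zeta$ on $Z$ satisfies*
$$\zeta(Z)\le4\,\zeta(Z\setminus W)+\tfrac32\max_s\|\theta_{s*}\zeta-\zeta\|.$$

*Proof.* Let $\delta$ be the maximum, and put $u_s(z)=\operatorname{sgn}(h(z)-h(\theta_sz))$. For $s\le m/2$ and $s'=s+m/2$ we have $u_s=-u_{s'}\circ\theta_s$, so $\int(u_s+u_{s'})\,d\zeta\le\delta$. Thus $u=\frac1m\sum_su_s$ has integral at most $\delta/2$. On the other hand, $u\ge\frac13-\frac43 1_{Z\setminus W}$. ∎

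## Proofs

The first of our two general statements is a version of [IS13, Theorem D] for arbitrary locally compact groups.

**Theorem D.** *Let $G$ be a locally compact second countable group and $H<G$ a countable subgroup. Consider the condition:*

$(*)$ *There is no sequence of Borel probability measures $\zeta_r$ on $G\setminus\{e\}$ such that $\zeta_r(V)\to1$ for every neighborhood $V$ of $e$ and $\|\mathrm{Ad}(\gamma)_*\zeta_r-\zeta_r\|\to0$ for every $\gamma\in H$, where $\mathrm{Ad}(\gamma)$ is conjugation by $\gamma$.*

*If $(*)$ holds, then $H\curvearrowright(G/\Lambda,\eta)$ is rigid for every discrete $\Lambda<G$ and every $H$-invariant probability measure $\eta$. Conversely, $(*)$ holds if $H\curvearrowright(G/\Lambda,m_{G/\Lambda})$ is rigid for one lattice $\Lambda$.*

*Remark.* If $G$ is a real Lie group, a sequence $\zeta_r$ as above yields, through the logarithm, an $H$-invariant probability measure on the projective space of the Lie algebra. Such measures are what is ruled out in [IS13], so Theorem D covers the actions treated there. Its short proof adapts arguments of [IS13] and [Bo15]; see [CT11] for the analogue for semidirect products with abelian groups. Our main work is the construction of groups satisfying $(*)$.

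**Theorem E.** *Let $\Gamma$ be a countably infinite group. Every pmp action $\Gamma\curvearrowright Y$ is a quotient of a free pmp action $\Gamma\curvearrowright(X,\mu)$, which is ergodic (respectively, mixing) if $Y$ is, and has the following properties.*

1. *Every non-amenable subgroup of $\Gamma$ acts rigidly on $(X,\mu)$.*
2. *If $\Gamma$ is exact, every subequivalence relation of the orbit equivalence relation splits as in Theorem C.*

*Remark.* Exactness is used only in Step 2 of the proof of (2). We do not know whether it can be dropped.

The construction borrows several standard devices: polynomial secret sharing [Sh79], a counting argument of the kind used for expander codes [SS96], and Riesz products. Expansion in non-amenable groups was combined with linear algebra over finite fields, for a different purpose, by Bartholdi [Ba19].

We now set up the notation. Fix a countably infinite group $\Gamma$.

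• **Shifts.** Given countably many non-zero finite $\mathbb F_2$-vector spaces $V_i$, $i\in I$, let $\Gamma$ act on $\mathbf X=\prod_{(g,i)\in\Gamma\times I}V_i$ by $(\gamma x)(g,i)=x(g\gamma,i)$. The pairs $(g,i)$ are called *sites*. The *weight* of $(g,i)$ is $\dim_{\mathbb F_2}V_i$, and $w(D)$ denotes the total weight of a set $D$ of sites. Write $D\gamma=\{(g\gamma,i):(g,i)\in D\}$. If $f$ depends only on $x_{|D}$, then $f\circ\gamma$ depends only on $x_{|D\gamma}$.

• **Rules.** A *rule* on $\mathbf X$ consists of an integer $k\ge1$, a clopen set $U\subset\mathbf X$, and a continuous map $\sigma=(\sigma_1,\dots,\sigma_m):\mathbf X\to\Gamma^m$, where $m=42k$, subject to two conditions. For $x\in\mathbf X$ put
$$E_x=\{g\in\Gamma:gx\in U\},\qquad\sigma_s^x(g)=\sigma_s(gx)\,g.$$
We require, for every $x\in\mathbf X$:

> (R1) each $\sigma_s^x$ is injective on $E_x$;
>
> (R2) $\big\|\sum_s1_{\sigma_s^x(E)}\big\|_2^2\le k^2|E|$ for every finite $E\subset E_x$.

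There are countably many rules, and there is at least one, since $U$ may be empty.

A rule is *constant* if $U=\mathbf X$ and $\sigma$ is constant. Every non-amenable subgroup $H<\Gamma$ contains a symmetric list that defines a constant rule. Indeed, by Kesten's criterion, the average of some finite list in $H$ has norm less than $1$ in the left regular representation of $\Gamma$. A power of this average has norm at most $1/42$. Repeat the corresponding list $21$ times and append the inverses.

• **The shift $\mathbf X$.** Our sites are triples $(g,j,n)$ with $j,n\ge0$. Put $V_{0,n}=\mathbb F_2$. Let $\mathbf X_j$ be the product over the sites with middle index less than $j$, and let $\mathbf Y=\mathbf X_1=(\mathbb F_2^{\mathbb N})^\Gamma$.

For $j\ge1$ we proceed inductively. Choose a rule $(k_j,U_j,\sigma_j)$ on $\mathbf X_j$. It depends on a finite set $B_j$ of sites. Let $\ell_j=\max\{j,42k_j,w(B_j)\}$, and let $\mathbb K_{j,n}$ be the field of degree $2^n\ell_j$ over $\mathbb F_2$. Let $V_{j,n}$ be the space of polynomials over $\mathbb K_{j,n}$ of degree less than $k_j$. Then $(g,j,n)$ has weight
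$$w_{j,n}=2^nk_j\ell_j.$$

From now on $\mathbf X$ is the product over all sites. Rules on $\mathbf X$ are exactly the pullbacks of rules on the spaces $\mathbf X_j$. We use two versions of the construction.

In the *linear version*, $\Gamma$ is non-amenable and the chosen rules run through all constant rules.

In the *universal version*, they run through all rules on $\mathbf X$. To arrange this, fix a surjection $j\mapsto(p_j,q_j)$ onto the pairs of positive integers, with $p_j\le j$. Enumerate the rules on each $\mathbf X_p$ as soon as it is defined, and at stage $j$ choose the pullback of the $q_j$-th rule on $\mathbf X_{p_j}$.

• **The stored data.** Enumerate all sites. For $j\ge1$, let $D_{j,n}$ consist of $(e,j,n)$ together with the longest initial segment of weight at most $w_{j,n}$. For each $j$, the sets $D_{j,n}$ cover all sites, and
$$w(B_j)\le w_{j,n},\qquad w(D_{j,n+1})\le4w_{j,n}.\tag{b}$$

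• **The subshift $X$.** Fix $j\ge1$ and $n\ge0$. Here and below we omit these indices when they are clear. Choose distinct $t_1,\dots,t_m\in\mathbb K_{j,n}$. The polynomials of degree less than $7k$ over $\mathbb K_{j,n}$ form an $\mathbb F_2$-space of dimension $7w_{j,n}$. By (b), we can choose an injective $\mathbb F_2$-linear map $x_{|D_{j,n+1}}\mapsto Q_x$ into this space.

Say that $x$ satisfies *condition $(j,n)$* if either $x\notin U_j$, or there is a polynomial $P_x$ of degree less than $7k$ such that
$$x(\sigma_s(x),j,n)(t_s)=P_x(t_s)+t_s^{7k}Q_x(t_s),\qquad s=1,\dots,m.\tag{c}$$
Let $X$ be the set of $x\in\mathbf X$ all of whose translates satisfy all these conditions. It is closed and $\Gamma$-invariant. In the linear version it is a subgroup of $\mathbf X$.

• **Heights.** For distinct $x,y\in X$ and $j\ge1$, put
$$h_j(x,y)=\min\{n:x_{|D_{j,n}}\ne y_{|D_{j,n}}\}.$$

**Lemma F.** *Let $x,y\in X\cap U_j$ be distinct points which agree on $D_{j,0}$, and suppose that $\sigma_j(x)=\sigma_j(y)=(\gamma_1,\dots,\gamma_m)$. Then $h_j(\gamma_sx,\gamma_sy)<h_j(x,y)$ for at least $2m/3$ indices $s$.*

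*Proof.* Write $h_j(x,y)=n+1$ with $n\ge0$, and apply condition $(j,n)$. Since $Q_x\ne Q_y$, the polynomials $P_x+t^{7k}Q_x$ and $P_y+t^{7k}Q_y$ are distinct. They have degree less than $14k=m/3$, so they differ at $t_s$ for at least $2m/3$ indices $s$. For such $s$, (c) shows that $\gamma_sx$ and $\gamma_sy$ differ at the site $(e,j,n)\in D_{j,n}$. ∎

The next lemma, which shows that $X$ is large, is the main point of the paper.

**Lemma G.** *Every $\Gamma$-invariant probability measure $\beta$ on $\mathbf Y$ is the projection of a $\Gamma$-invariant probability measure $\mu$ on $X$ such that the matrix coefficients of $L^2(\mu)\ominus L^2(\beta)$ vanish at infinity. In the linear version, if $\beta$ is Haar measure, then $\mu$ can be taken to be the Haar measure of $X$.*

*Proof.* Call $(g,j,n)$ an *upper site* if $j\ge1$. For $y\in\mathbf Y$, let $\lambda_y$ be the product of $\delta_y$ and the uniform measures at the upper sites.

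For $j\ge1$ and $n\ge0$, fix a non-trivial character $\psi:\mathbb K_{j,n}\to\{\pm1\}$, and let
$$\mathcal C=\Big\{c\in\mathbb K_{j,n}^m:\ \sum_sc_sP(t_s)=0\text{ whenever }\deg P<7k\Big\}.$$
By Lagrange interpolation, a non-zero $c\in\mathcal C$ has more than $7k$ non-zero entries. Define
$$\phi_{j,n}(x)=1_{U_j}(x)\sum_{c\in\mathcal C\setminus\{0\}}\ \prod_{s=1}^m\psi\Big(c_s\big[x(\sigma_s(x),j,n)(t_s)-t_s^{7k}Q_x(t_s)\big]\Big).$$
The function $1+\phi_{j,n}$ equals $1$ off $U_j$. On $U_j$, by orthogonality of characters, it equals $|\mathcal C|$ where condition $(j,n)$ holds and $0$ elsewhere.

For an upper site $a=(g,j,n)$, put $\phi_a=\phi_{j,n}\circ g$. For finite sets $\mathcal E,\mathcal A$ of upper sites, put
$$\phi_{\mathcal E}=\prod_{a\in\mathcal E}\phi_a,\qquad\Phi_{\mathcal A}=\prod_{a\in\mathcal A}(1+\phi_a)=\sum_{\mathcal E\subset\mathcal A}\phi_{\mathcal E}\ \ge0.$$

**Claim.** *If $f$ depends only on a finite set $D$ of sites and $w(\mathcal E)>w(D)$, then $\int f\phi_{\mathcal E}\,d\lambda_y=0$.*

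To prove this, let
$$D'=D\cup\bigcup_{(g,j,n)\in\mathcal E}(B_j\cup D_{j,n+1})g.$$
By (b), $w(D')\le w(D)+5w(\mathcal E)<6w(\mathcal E)$.

Condition on $x_{|D'}$. This fixes $f(x)$. For each $a=(g,j,n)\in\mathcal E$, it also fixes $1_{U_j}(gx)$, the polynomial $Q_{gx}$, and the elements $g_{a,s}=\sigma_s^x(g)$ given by the $j$-th rule. We may assume that $gx\in U_j$ for all these $a$, since otherwise the integrand is zero. The integrand is then a linear combination of functions
$$\chi(x)=\prod_{a=(g,j,n)\in\mathcal E}\ \prod_s\psi\big(c_{a,s}\,x(g_{a,s},j,n)(t_s)\big),$$
where each $c_a$ is a non-zero element of the corresponding space $\mathcal C$.

Such a $\chi$ is a product of characters $\chi_b$, one for each upper site $b$. We show that the sites with $\chi_b\ne1$ have total weight at least $6w(\mathcal E)$. One of them then lies outside $D'$, and integrating over it gives zero.

Fix $(j,n)$ and let $E=\{g:(g,j,n)\in\mathcal E\}$. Consider the pairs $(a,s)$ with $a=(g,j,n)\in\mathcal E$. Call such a pair *active* if $c_{a,s}\ne0$; there are at least $7k|E|$ active pairs. Let $d(g')$ be the number of all pairs with $g_{a,s}=g'$. By (R1) and (R2),
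$$\sum_{g':\,d(g')>k}d(g')\le\frac1k\sum_{g'}d(g')^2\le k|E|.$$
So at least $6k|E|$ active pairs land on points $g'$ with $d(g')\le k$. Hence at least $6|E|$ such points receive an active pair.

For such a point $g'$ and $b=(g',j,n)$, we have
$$\chi_b(v)=\psi\Big(\sum_{g_{a,s}=g'}c_{a,s}\,v(t_s)\Big),\qquad v\in V_{j,n}.$$
The sum has at most $k$ terms, its coefficients are not all zero, and by (R1) its indices $s$ are distinct. Evaluations at $k$ distinct points are linearly independent on $V_{j,n}$, so $\chi_b\ne1$. These sites have total weight at least $6|E|w_{j,n}$. Summing over $(j,n)$ proves the Claim.

Taking $f=1$ and $D=\emptyset$, we see that each $\Phi_{\mathcal A}\lambda_y$ is a probability measure. We next show that these measures converge as $\mathcal A$ increases.

Choose a finite non-empty set $N_{j,n}$ of sites which determines $\phi_{j,n}$, and put $N_a=N_{j,n}g$ for $a=(g,j,n)$. A *chain from $D$* is a sequence of upper sites $a_1,\dots,a_l$ such that $N_{a_1}$ meets $D$ and each $N_{a_i}$ meets $N_{a_{i+1}}$. Let $\mathcal A(D,M)$ be the union of all chains from $D$ that have at most $M$ terms, each of weight at most $M$. This set is finite, because $w_{j,n}\ge2^nj$.

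Suppose that $f$ depends only on $D$, that $w(D)\le M$, and that $\int f\phi_{\mathcal E}\,d\lambda_y\ne0$. The Claim gives $w(\mathcal E)\le M$. Let $\mathcal E'$ be the set of elements of $\mathcal E$ not reached by a chain from $D$ inside $\mathcal E$. The functions $\phi_{\mathcal E'}$ and $f\phi_{\mathcal E\setminus\mathcal E'}$ depend on disjoint sets of sites, so they are independent. Hence $\int\phi_{\mathcal E'}\,d\lambda_y\neq0$, and the Claim forces $\mathcal E'=\emptyset$. Thus $\mathcal E\subset\mathcal A(D,M)$. We conclude that
$$\int f\,\Phi_{\mathcal A}\,d\lambda_y\quad\text{is the same for all finite }\mathcal A\supset\mathcal A(D,M).\tag{d}$$

Therefore $\Phi_{\mathcal A}\lambda_y$ converges weakly to a probability measure $\mu_y$ on the fiber over $y$, which depends continuously on $y$. It vanishes on each clopen set $\{1+\phi_a=0\}$, so $\mu_y(X)=1$. Since $\Phi_{\mathcal A}\circ g=\Phi_{\mathcal Ag}$ and $g_*\lambda_y=\lambda_{gy}$, we have $g_*\mu_y=\mu_{gy}$. Thus $\mu=\int\mu_y\,d\beta(y)$ is invariant and projects to $\beta$.

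Now let $f_1,f_2$ be real functions depending only on a finite set $D$. Put $M=2w(D)$, $\mathcal A=\mathcal A(D,M)$ and $\bar D=D\cup\bigcup_{a\in\mathcal A}N_a$. Note that $\mathcal A(D\cup Dg,M)=\mathcal A\cup\mathcal Ag$. For all but finitely many $g$, the sets $\bar D$ and $\bar Dg$ are disjoint, and then so are $\mathcal A$ and $\mathcal Ag$. For such $g$, (d) and independence give
$$\mu_y\big(f_1\cdot(f_2\circ g)\big)=\int(f_1\Phi_{\mathcal A})\cdot\big((f_2\Phi_{\mathcal A})\circ g\big)\,d\lambda_y=\mu_y(f_1)\,\mu_{gy}(f_2)$$
for every $y$. So the matrix coefficient of the projections of $f_1,f_2$ to $L^2(\mu)\ominus L^2(\beta)$ is finitely supported. By density, all matrix coefficients of this space vanish at infinity.

Finally, consider the linear version with $\beta$ equal to Haar measure. Then $\int\lambda_y\,d\beta$ is the Haar measure of $\mathbf X$, and each $\Phi_{\mathcal A}$ is invariant under translation by $X$. Hence so is $\mu$, which is therefore the Haar measure of $X$. ∎

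*Proof of Theorem D.* Suppose that $H\curvearrowright(G/\Lambda,\eta)$ is not rigid. By Proposition 1, there is an $H$-admissible sequence with $\sup_r\nu_r(\Delta)<1$. Let $\nu_r'$ be the normalized restriction of $\nu_r$ to the complement of $\Delta$. These measures are still asymptotically $H$-invariant. By (a), for any countable Borel partition of $G/\Lambda$, the $\nu_r'$-probability that $x$ and $y$ lie in the same piece tends to $1$.

Let $\tau:G/\Lambda\to G$ be a Borel section. Put $z(x,y)=\tau(x)\tau(y)^{-1}$ and $\zeta_r=z_*\nu_r'$, a probability measure on $G\setminus\{e\}$. Given a neighborhood $V$ of $e$, take a countable partition whose pieces $A$ satisfy $\tau(A)\tau(A)^{-1}\subset V$. This shows that $\zeta_r(V)\to1$.

Given $\gamma\in H$, partition according to the value of $\tau(\gamma x)^{-1}\gamma\tau(x)\in\Lambda$. For $x,y$ in the same piece, $z(\gamma x,\gamma y)=\gamma z(x,y)\gamma^{-1}$. Hence $\|\mathrm{Ad}(\gamma)_*\zeta_r-\zeta_r\|\to0$, and $(*)$ fails.

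Conversely, let $\zeta_r$ violate $(*)$ and let $\Lambda$ be a lattice. Let $\nu_r$ be the image of $m_{G/\Lambda}\times\zeta_r$ under $(x,g)\mapsto(x,gx)$. Its marginals are $m_{G/\Lambda}$. The second admissibility condition follows from continuity of the representation of $G$ on $L^2(G/\Lambda)$, and the third from
$$\|(\gamma\times\gamma)_*\nu_r-\nu_r\|\le\|\mathrm{Ad}(\gamma)_*\zeta_r-\zeta_r\|.$$
The stabilizers $G_x$ are discrete, so $\nu_r(\Delta)=\int\zeta_r(G_x\setminus\{e\})\,dm_{G/\Lambda}(x)\to0$ by dominated convergence. Thus the action is not rigid. ∎

*Proof of Theorem E.* Multiplying $Y$ by a Bernoulli shift, we may assume that it is free; this preserves ergodicity and mixing. A Borel injection $\pi:Y\to\mathbb F_2^{\mathbb N}$ gives an equivariant embedding $y\mapsto(\pi(gy))_g$, which identifies $Y$ with some $(\mathbf Y,\beta)$. Take the universal version of $X$ and the measure $\mu$ from Lemma G. Then $\Gamma\curvearrowright(X,\mu)$ is free, and it is ergodic or mixing whenever $Y$ is.

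(1) Let $H<\Gamma$ be non-amenable. For some $j$, the $j$-th rule is constant and given by a symmetric list $\gamma_1,\dots,\gamma_m\in H$. Let $\nu_r$ be $H$-admissible. Apply Proposition 2 to $Z=(X\times X)\setminus\Delta$, the maps $\gamma_s\times\gamma_s$, the function $h_j$ and the measures $\nu_{r|Z}$. By Lemma F, $W$ contains all distinct pairs that agree on $D_{j,0}$. Hence $\nu_r(Z\setminus W)\to0$ by (a), and so $\nu_r(Z)\to0$. By Proposition 1, the action of $H$ is rigid.

(2) Let $R$ be a subequivalence relation. By exhaustion, there is an $R$-invariant set $X_0$, maximal up to null sets, on which $R$ is hyperfinite. Let $X_1$ be its complement. We may assume that $\mu(X_1)>0$ and that all points of $X_1$ have trivial stabilizer. Hyperfiniteness passes from a set to its saturation, so $R$ is not hyperfinite on any non-null subset of $X_1$. Fix $\varepsilon>0$.

**Step 1.** *There are a Borel set $X'\subset X_1$ with $\mu(X_1\setminus X')<\varepsilon$ and a symmetric list $\theta_1,\dots,\theta_m\in[R_{|X'}]$, with $m=42k$, such that*
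$$\Big\|\sum_s\theta_{s*}v\Big\|_2\le\frac k2\|v\|_2\tag{e}$$
*for every finitely supported function $v$ on $X'$. The norms are taken for counting measure.*

We use Kaimanovich's theorem [Ka97], in the form of [El12, Proposition 2.2]. It says that a bounded degree pmp graph is hyperfinite if, in every induced subgraph on a set of positive measure, almost every component has isoperimetric constant zero.

Let $A'\subset X_1$ be non-null. The relation $R_{|A'}$ is generated by countably many Borel involutions. Increasing unions of hyperfinite pmp relations are hyperfinite, so finitely many of these involutions, $\tau_1,\dots,\tau_d$, define a non-hyperfinite graph. By the theorem, after discarding some components, we find a non-null Borel set $A\subset A'$ on which the induced components have isoperimetric constants bounded away from zero.

For $x\in A$, set $\tau_i'x=\tau_ix$ if $\tau_ix\in A$, and $\tau_i'x=x$ otherwise. By Cheeger's inequality, the positive operator $\frac1{2d}\sum_i(1+\tau_{i*}')$ has norm less than $1$ on $\ell^2(A)$. Some power of it has norm at most $1/84$, and this power is the average of a finite list in $[R_{|A}]$.

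By exhaustion, finitely many disjoint sets $A$ of this kind cover $X_1$ up to measure less than $\varepsilon$. Let $X'$ be their union. Repeat their lists to reach a common length $21k$, glue them, and append the inverses. This gives (e).

**Step 2.** *There are a rule $(k,U,\sigma)$ on $\mathbf X$ and a Borel set $X''\subset X'\cap U$ such that $\mu(X_1\setminus X'')<3\varepsilon$ and $\theta_sx=\sigma_s(x)x$ for all $x\in X''$ and all $s$.*

For a finite non-empty $T_0\subset\Gamma$, define $\omega:\mathbf X\to T_0^m\cup\{\ast\}$ as follows. Put $\omega(x)=(\gamma_1,\dots,\gamma_m)$ if $x\in X'$ and $\theta_sx=\gamma_sx$ with $\gamma_s\in T_0$ for all $s$. Otherwise put $\omega(x)=\ast$. Choose $T_0$ so large that $\mu(\omega\ne\ast)>\mu(X_1)-2\varepsilon$, and let $T=T_0^{-1}T_0$.

Since $\Gamma$ is exact, there are a finite set $F\subset\Gamma$ and non-negative unit vectors $\xi_g\in\ell^2(\Gamma)$, supported in $Fg$, with $\langle\xi_g,\xi_{g'}\rangle\ge\frac12$ whenever $g'g^{-1}\in T$ [BO08, Theorem 5.1.6]. Put $L=F^{-1}F\cup T$. Choose a continuous map $\omega':\mathbf X\to T_0^m\cup\{\ast\}$ with $\mu(\omega\ne\omega')<\varepsilon/|L|$, and define
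$$U=\{x:\ \omega'(x)\ne\ast,\text{ and there is }x'\in\mathbf X\text{ with }\omega'(gx)=\omega(gx')\text{ for all }g\in L\},$$
$$X''=\{x:\ \omega(x)\ne\ast,\text{ and }\omega'(gx)=\omega(gx)\text{ for all }g\in L\}.$$
The set $U$ is clopen, since membership depends only on $(\omega'(gx))_{g\in L}$. Let $\sigma=\omega'$ on $U$ and $\sigma=(e,\dots,e)$ elsewhere. Then $X''$ has the stated properties. It remains to check (R1) and (R2).

Fix $x\in\mathbf X$. For $g,g'\in E_x$, let $\kappa(g,g')$ be the number of pairs $(s,s')$ with $\sigma_s^x(g)=\sigma_{s'}^x(g')$. It vanishes unless $g'g^{-1}\in T$.

Given $g_0\in E_x$, choose $x'$ witnessing that $g_0x\in U$, and put $\iota(g)=gg_0^{-1}x'$. Since $x'\in X'$, the map $\iota$ is injective on $\Gamma$. By the definition of $U$,
$$\iota(g)\in X'\quad\text{and}\quad\iota(\sigma_s^x(g))=\theta_s(\iota(g))\qquad\text{for }g\in E_x\cap Lg_0.\tag{f}$$
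If $g\in E_x$ and $\sigma_s^x(g)=\sigma_s^x(g_0)$, then $g\in Tg_0$, and (f) gives $g=g_0$. This proves (R1).

If $v$ is a real function supported in $E_x\cap Lg_0$, then (e) and (f) give
$$\sum_{g,g'}\kappa(g,g')v(g)v(g')=\Big\|\sum_s\theta_{s*}\iota_*v\Big\|_2^2\le\frac{k^2}4\|v\|_2^2.\tag{g}$$
We pass to a global bound by the usual norm localization argument (compare [Sa14]). Let $E\subset E_x$ be finite, and put $v_z(g)=1_E(g)\xi_g(z)$ for $z\in\Gamma$. If $v_z(g_0)\ne0$, then $v_z$ is supported in $E_x\cap F^{-1}Fg_0$, so (g) applies to it. Therefore
$$\Big\|\sum_s1_{\sigma_s^x(E)}\Big\|_2^2=\sum_{g,g'\in E}\kappa(g,g')\le2\sum_z\sum_{g,g'}\kappa(g,g')v_z(g)v_z(g')\le\frac{k^2}2\sum_z\|v_z\|_2^2=\frac{k^2}2|E|.$$
This proves (R2).

**Step 3.** *The relation $R_{|X_1}$ is rigid.*

We are in the universal version, so the rule from Step 2 is the $j$-th rule for some $j$. Extend each $\theta_s$ by the identity to $X_1$. Let $\nu_r$ be an $[R_{|X_1}]$-admissible sequence for the normalized measure on $X_1$. Apply Proposition 2 to $Z=(X_1\times X_1)\setminus\Delta$, the maps $\theta_s\times\theta_s$ and the function $h_j$.

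Partition $X''$ according to the values of $\sigma(x)$ and $x_{|D_{j,0}}$. By Lemma F, every pair of distinct points in the same piece belongs to $W$. By (a),
$$\limsup_r\nu_r(Z)\le4\limsup_r\nu_r(Z\setminus W)\le\frac{12\varepsilon}{\mu(X_1)}.$$
Since $\varepsilon$ is arbitrary, $\nu_r(\Delta)\to1$, and Proposition 1 applies. ∎

We can now deduce the statements of the introduction.

*Proof of Theorem A.* Let $C=X$ be the compact group given by the linear version. By Lemma G, $C$ surjects onto $\mathbf Y$. Its dual is thus a countably infinite $\mathbb F_2$-vector space, so $C\cong(\mathbb Z/2\mathbb Z)^{\mathbb N}$.

Put $G=C\rtimes\Gamma$. The action $\Gamma\curvearrowright G/\Gamma$ is the shift action on $C$ with Haar measure. The Bernoulli shift $\mathbf Y$ is free and mixing, so Lemma G gives (2).

Let $H<G$ be countable and non-amenable. Since $C$ is abelian, the image of $H$ in $\Gamma$ is non-amenable. Hence $H$ contains a symmetric list whose image $\gamma_1,\dots,\gamma_m$ is the $j$-th constant rule, for some $j$. Conjugation by the $s$-th element of this list acts on $C$ as $\gamma_s$.

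Apply Proposition 2 to these conjugations on $Z=G\setminus\{e\}$, with $h(z)=h_j(z,0)$ for $z\in C\setminus\{0\}$ and $h=0$ off $C$. By Lemma F, $W$ contains every non-trivial element of the open subgroup $\{z\in C:z_{|D_{j,0}}=0\}$. A sequence violating $(*)$ would therefore satisfy $1=\zeta_r(Z)\to0$. So $(*)$ holds, and Theorem D applies. Lattices of $G$ are countable, and they are non-amenable because $G$ is. This proves (1).

By [Po06, Proposition 5.1], the pair $(\Gamma\ltimes\hat C,\hat C)$ has relative property (T). If $\Gamma$ has property (T), it follows that $\Gamma\ltimes\hat C$ does too. Hence so does $L(\Gamma\ltimes\hat C)=L^\infty(G/\Gamma)\rtimes\Gamma$, which is a $\mathrm{II}_1$ factor by (2). ∎

*Proof of Corollary B.* Theorem E gives (1) ⇒ (3), and the one-point action gives (3) ⇒ (2). A free pmp action of an infinite group is on a non-atomic space, where amenable groups never act rigidly [Po06]. Thus (2) ⇒ (1).

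The proof of Theorem A gives (1) ⇒ (4), with $A=\hat C$. If $\Gamma$ is amenable and $A$ is infinite, the regular representation of $\Gamma\ltimes A$ has almost invariant vectors but no non-zero $A$-invariant vector. Thus (4) ⇒ (1). ∎

*Proof of Theorem C.* Apply Theorem E to the one-point space $Y$. ∎

## References

[Ba19] L. Bartholdi, with an appendix by D. Kielak: *Amenability of groups is characterized by Myhill's theorem*, J. Eur. Math. Soc. **21** (2019), 3191–3197.

[Bo15] M. Bouljihad: *Rigidity for group actions on homogeneous spaces by affine transformations*, arXiv:1502.04339.

[Bo16] M. Bouljihad: *Existence of rigid actions for finitely-generated non-amenable linear groups*, arXiv:1606.05911.

[BO08] N. P. Brown, N. Ozawa: *C\*-algebras and finite-dimensional approximations*, Graduate Studies in Mathematics 88, Amer. Math. Soc., 2008.

[CT11] Y. Cornulier, R. Tessera: *A characterization of relative Kazhdan property T for semidirect products with abelian groups*, Ergodic Theory Dynam. Systems **31** (2011), 793–805.

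[El12] G. Elek: *Finite graphs and amenability*, J. Funct. Anal. **263** (2012), 2593–2614; arXiv:1204.0449.

[Fe06] T. Fernós: *Relative property (T) and linear groups*, Ann. Inst. Fourier **56** (2006), 1767–1804.

[Ga08] D. Gaboriau: *Relative property (T) actions and trivial outer automorphism groups*, arXiv:0804.0358.

[Io07] A. Ioana: *Orbit inequivalent actions for groups containing a copy of $F_2$*, arXiv:math/0701027.

[Io10] A. Ioana: *Relative property (T) for the subequivalence relations induced by the action of $\mathrm{SL}_2(\mathbb Z)$ on $\mathbb T^2$*, Adv. Math. **224** (2010), 1589–1617.

[IS13] A. Ioana, Y. Shalom: *Rigidity for equivalence relations on homogeneous spaces*, Groups Geom. Dyn. **7** (2013), 403–417; arXiv:1010.3778.

[IV10] A. Ioana, S. Vaes: *Rigid actions need not be strongly ergodic*, arXiv:1006.4502.

[Ka97] V. A. Kaimanovich: *Amenability, hyperfiniteness, and isoperimetric inequalities*, C. R. Acad. Sci. Paris Sér. I Math. **325** (1997), 999–1004.

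[Po06] S. Popa: *On a class of type II₁ factors with Betti numbers invariants*, Ann. of Math. **163** (2006), 809–899.

[Sa14] H. Sako: *Property A and the operator norm localization property for discrete metric spaces*, J. Reine Angew. Math. **690** (2014), 207–216.

[Sh79] A. Shamir: *How to share a secret*, Comm. ACM **22** (1979), 612–613.

[SS96] M. Sipser, D. A. Spielman: *Expander codes*, IEEE Trans. Inform. Theory **42** (1996), 1710–1722.
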